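\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\sC}{\mathsf C}
\newcommand{\sK}{\mathsf K}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
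\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title[Global stability in ideal Hall-MHD]{Global stability of a uniform magnetic field in ideal Hall magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional Hall-MHD equations, with neither viscosity nor resistivity, near a nonzero constant magnetic field. The linear waves are whistler and ion cyclotron waves. Their phases have the form $\xi_3h(|\xi|)$ and they decay at the non-integrable rate $t^{-1}$. We prove weighted dispersive estimates for these phases and use them to show that every small, smooth and localized perturbation exists for all time and scatters. No symmetry is assumed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

At scales comparable to the ion inertial length, a plasma carries its magnetic field with the electrons and no longer with the bulk flow. The resulting Hall term \cite{Li} turns Alfv\'en waves into whistler and ion cyclotron waves. Without this term, a uniform field is globally stable \cite{BSS}, because only counter-propagating waves interact. With it, co-propagating waves interact as well, and the Sobolev energy estimates lose a derivative. In this paper we show that the uniform field is nevertheless globally stable.

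The ideal Hall-MHD equations for a velocity $u$ and a magnetic field $e_3+b$ on $\R^3$ are
\begin{equation}\label{eq:nl}
\begin{split}
\p_tu+(u\cdot\nabla)u+\nabla\pi&=\curl b\times(e_3+b),\\
\p_tb&=\curl\big((u-\curl b)\times(e_3+b)\big),\\
\dive u&=\dive b=0.
\end{split}
\end{equation}
Any nonzero constant field and any positive Hall coefficient reduce to \eqref{eq:nl} by rotation and scaling. For $U=(u,b)$, the linearized system reads
\[
\p_tU+\sC\p_3U=0,\qquad \sC(u,b)=(-b,\ \curl b-u).
\]
On divergence-free fields of frequency $r=|\xi|$, the curl has eigenvalues $\pm r$. Hence $\sC$ has the four eigenvalues
\begin{equation}\label{eq:h}
h(r)=\pm\sqrt{1+r^2/4}\pm r/2 ,
\end{equation}
which we call branches. Those with $|h|>1$ are whistler waves and those with $|h|<1$ are ion cyclotron waves. The eigenprojections are orthogonal and satisfy $|\p^\alpha\Pi_h(\xi)|\lesssim r^{-|\alpha|}$. The linear flow is
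\[
S(t)=\sum_he^{-it\sigma(D)}\Pi_h,\qquad \sigma(\xi)=\xi_3h(|\xi|).
\]

\begin{thm}\label{thm:main}
There are $N\in\mathbb N$ and $\eps_0,C>0$ with the following property. If $U_0=(u_0,b_0)$ is divergence free and $\eps=\|\jb x^NU_0\|_{H^N}\le\eps_0$, then \eqref{eq:nl} has a unique solution $U\in C([0,\infty);H^{N-1})$ with $U(0)=U_0$. For $t\ge0$ and $T\ge1$,
\[
\|U(t)\|_{H^N}\le C\eps(1+t)^{C\eps},\qquad
\Big(\frac1T\int_T^{2T}\|U(t)\|_{W^{2,\infty}}^2dt\Big)^{1/2}\le\frac{C\eps}T .
\]
Moreover, there is $U_+\in L^2$ such that $\|U(t)-S(t)U_+\|_{L^2}\le C\eps(1+t)^{-1/2}$.
\end{thm}

\begin{remark}
We obtain the rate $t^{-1}$ on average over dyadic intervals, not at each time. We do not claim that the threshold is uniform as the Hall coefficient tends to zero.
\end{remark}

\subsection{Literature overview}
For the stability of Alfv\'en waves without the Hall term we refer to \cite{BSS,HXY,WZ}. With viscosity and resistivity, small global solutions of Hall-MHD were constructed in \cite{CDL}. Without resistivity the equations are ill-posed near degenerate magnetic fields \cite{CW,JO1}. Near a uniform field, Jeong and Oh \cite{JO2} proved local well-posedness for electron MHD, which is the magnetic equation with $u=0$, and announced the corresponding local result for Hall-MHD. We know of no earlier global result for \eqref{eq:nl} with general localized data.

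Our starting point is the work of Knobel and Yao \cite{KY} on rotating MHD. They observed that the Hessian of $\xi_3h(|\xi|)$ keeps two nondegenerate directions. From this they deduced $t^{-1}$ decay, and a lifespan of order $\eps^{-2}$ up to a logarithm. All of our dispersive estimates start from their description of the Hessian.

The closest global results are those of Guo, Pausader and Widmayer \cite{GPW} and of Ren and Tian \cite{RT} for the rotating Euler equations. They use a scaling symmetry that \eqref{eq:nl} does not have. We follow them in exploiting the rotation about the axis, and our null structure is the analogue of the Beltrami cancellation in \cite{RT}. It comes from the classical formulation of Hall-MHD with two frozen-in fields; see \cite{MY}. We also use the method of space-time resonances \cite{GMS,GNT}, with profiles decomposed dyadically in space as in \cite{GIP}. Local smoothing of whistler waves in the $x_3$ direction is the mechanism of \cite{JO2}. Building the weight from the density of another wave is an idea from bilinear virial identities \cite{PV}.

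\subsection{Weighted dispersive estimates}
We write $x=(x_\perp,x_3)$, and similarly for other vectors. We denote
\[
\theta=\frac{\xi_3}r,\qquad v=\nabla\sigma=he_3+\theta h'\xi,\qquad
s=1-\theta^2\Big(3+\frac{rh''}{h'}\Big).
\]
The set $v(\{s=0\})$ is a caustic, and $d(\cdot)$ is the distance to it, truncated at $1$. To treat low frequencies, we also allow $h$ to be a rescaled branch
\begin{equation}\label{eq:hrho}
h_\varrho(r)=\varrho^{-1}\big(h(\varrho r)-h(0)\big),\qquad 0\le\varrho\le1,
\end{equation}
which equals $\pm r/2$ for $\varrho=0$.

Given $L\ge2$, we write $A\la B$ if $A\lesssim L^CB$ for an absolute exponent $C$. A symbol is \emph{regular} if it is supported in $L^{-C}\le|\xi|\le L^C$ and $|\p^\alpha a|\lesssim_\alpha L^{C(1+|\alpha|)}$. Let $\Omega$ be the Lie derivative along $x_1\p_2-x_2\p_1$. We put $[g]=\sum_{j\le n_0}\|\Omega^jg\|_{L^2}$, where $n_0$ is a large absolute constant.

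\begin{thm}\label{thm:disp}
Let $h$ be given by \eqref{eq:hrho}. Let $a$ be regular with $|\xi_\perp|\ga1$ on its support, and let $u=e^{-it\sigma(D)}a(D)g$ with $t>0$.
\begin{enumerate}
\item[(i)] If $|s|\ga1$ on $\supp a$, then
\[
\jb{x_\perp}^{1/2}|u(t,x)|\la t^{-1}\sum_{j\le n_0}\|\jb{x_\perp}^{-1/2}\Omega^jg\|_{L^1}.
\]
\item[(ii)] If $g$ is supported in $|x|\le R$, where $1\le R\le t$, and $\rho=R/t+t^{-2/3}$, then
\[
\jb{x_\perp}^{1/2}|s(D)^ju(t,x)|\la t^{-1}R\,\big(d(x/t)+\rho\big)^{(2j-1)/4}\,[g],\qquad j=0,1 .
\]
\end{enumerate}
\end{thm}

\subsection{Proof strategy and overview}
The slow decay comes from equatorial frequencies, $\theta\approx0$, and it is concentrated near the $x_3$-axis. In Section \ref{sec:disp} we show that all other frequencies have integrable decay once the profile has $\beta>\frac12$ moments. For equatorial frequencies we use Theorem \ref{thm:disp}(i) instead.

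In Section \ref{sec:nl} we split the nonlinearity into two main parts. The first contains the critical interactions on the axis and is controlled by an energy identity. The second vanishes when both inputs are equatorial. Its oscillation gives a small gain over $\beta=\frac12$, and we do not need to locate its space-time resonances. The appendix contains the geometry of the group velocity and the high-order energy estimate.

\section{Preliminaries}\label{sec:pre}

\begin{lemma}\label{lem:geo}
Let $h$ be as in \eqref{eq:h} or \eqref{eq:hrho}.
\begin{enumerate}
\item[(a)] The Hessian of $\sigma$ has the eigenvalue $\theta h'$ in the azimuthal direction, and determinant $-(h')^2s$ in the meridian plane. Its rank is at least two. Also $s\ge1-\frac{13}4\theta^2$.
\item[(b)] In the variables $(r,\theta^2)$ we have $\p_rv_3\ne0$, and each level curve of $v_3$ is a graph over $\theta^2\in[0,1]$. Along it, $s$ has negative derivative and changes sign. The function $|v_\perp|^2$ vanishes at both ends, and its derivative is a positive multiple of $s$.
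\item[(c)] For the four branches \eqref{eq:h}, the ranges of $v_3$ are $\pm(0,1)$ and $\pm(1,\infty)$. Moreover $\min(1,r)\lesssim|v_3-h(0)|\lesssim r$.
\end{enumerate}
\end{lemma}

The proof is in the appendix. By (b), $(v_3,s)$ can replace $(r,\theta^2)$ as coordinates, and $v$ has a fold along $s=0$. On a given branch, $v$ and the sign of $s$ determine $\xi$ up to sign. All these functions are semialgebraic in $(\varrho,\xi)$. We shall use the \L ojasiewicz inequality in the following form: a positive nonincreasing semialgebraic function of $L\ge2$ is $\gtrsim L^{-C}$ \cite[\S2.6]{BCR}. Thus the nonvanishing statements of Lemma \ref{lem:geo} hold on the support of a regular symbol with lower bounds $\ga1$, uniformly in $\varrho$. In particular, $s^2\la d(v)\la s^2$ there for the branches \eqref{eq:hrho}.

\subsection*{Parameters and norms}
We fix a small absolute constant $\gamma>0$ and a large absolute integer $N_1$, and we put $\beta=\frac12+\gamma$. Then we choose $\epsilon>0$ small, then $N$ large, and finally $\eps_0$ small. We work on $I=[T,2T]$, or on an initial part of it, with $T\ge1$ dyadic. Unless stated otherwise, $L=2T^\epsilon$. Thus $\la$ absorbs logarithms, and any fixed negative power of $T$ absorbs the loss in $\la$. Errors of relative size $T^{-5}$ are called negligible.

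Let $\Gamma^a$ denote words in $\p_1,\p_2,\p_3,\Omega$, and set
\[
\|g\|_n^2=\sum_{|a|\le n}\|\Gamma^ag\|_{L^2}^2,\qquad
\|g\|_{n,\beta}=\sum_{|a|\le n}\|\jb x^\beta\Gamma^ag\|_{L^2}.
\]
For dyadic $k$, $P_k$ is the Littlewood--Paley projection to $k/2\le|\xi|\le2k$. We fix an even cutoff $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The equatorial cutoff is
\[
Z_\delta=\sum_kP_k\,\chi\big(D_3/(\delta k)\big),\qquad 0<\delta\le\tfrac1{10}.
\]
A regular symbol of two frequencies is a rapidly convergent sum of products, by Fourier series. We therefore estimate the corresponding bilinear operators as products.

\subsection*{Rescaling and localization}
For a wave on one branch with $\varrho\la|\xi|\la\varrho$, we write
\[
u(t,x)=\varrho^{3/2}\tilde u\big(\varrho^2t,\varrho(x-h(0)te_3)\big),\qquad \tau=\varrho^2T .
\]
Then $\tilde u$ has the branch $h_\varrho$. By Hardy's inequality, the data satisfy
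\begin{equation}\label{eq:scale}
\|\jb x^\beta\tilde g\|_{L^2}\la\varrho^\beta\|\jb x^\beta g\|_{L^2}.
\end{equation}
If $[\jb x^\beta g]\le1$, radial cutoffs give $g=\sum_{R\ge1}g_R$, with $R$ dyadic, $g_R$ supported in $|x|\le R$, and $[g_R]\lesssim R^{-\beta}$. We call $g_R$ an atom of radius $R$. Suppose that each derivative of a cutoff $a$ costs at most $R'$. Then repeated integration by parts shows that, for $t\sim\tau$, the wave $e^{-it\sigma(D)}a(D)g_R$ is negligible outside the set
\begin{equation}\label{eq:loc}
\dist\big(x/t,v(\supp a)\big)\la(R+R')/t+t^{-1/2}.
\end{equation}
We also recall Kato's smoothing estimate. If $e$ is a unit vector and $|e\cdot v-c|\ge\kappa$ on $\supp\hat g$, then
\begin{equation}\label{eq:kato}
\sup_y\int_\R\int_{e\cdot x=ct+y}|e^{-it\sigma(D)}g|^2\lesssim\kappa^{-1}\|g\|_{L^2}^2 .
\end{equation}
This is Plancherel's theorem after replacing $e\cdot\xi$ by $\sigma-ce\cdot\xi$, a change of variables of bounded multiplicity.

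\begin{definition}
The norm $\|F\|_\cA$ is the infimum of $\int\|g_\alpha\|_{L^2}d\alpha$ over all representations $F(t)=\int\phi_\alpha(t)S(t)g_\alpha\,d\alpha$ on $I$ with scalar functions $|\phi_\alpha|\le1$.
\end{definition}

Space-time Lebesgue estimates for free waves with $L^2$ data extend to $\cA$. Put $\cI F=\int_T^tS(t-t')F(t')dt'$. Clearly $\|\cI F\|_\cA\le\|F\|_{L^1L^2}$. For any extension of $F$ in time, let $\tilde F(\mu)=\int e^{-it\mu}S(-t)F(t)dt$. Since $|\int_T^te^{it'\mu}dt'|\lesssim\min(T,|\mu|^{-1})$, Fourier inversion also gives
\begin{equation}\label{eq:duh}
\|\cI F\|_\cA\lesssim\log(2+T\mu_0)\sup_{|\mu|\le\mu_0}\|\tilde F(\mu)\|_{L^2}+\mu_0^{-1/2}\|F\|_{L^2L^2}.
\end{equation}

\section{Proof of dispersive estimates}\label{sec:disp}

\begin{proof}[Proof of Theorem \ref{thm:disp}]
Expand $a$ and $g$ in Fourier series in the azimuthal angle. The bounds below are polynomial in the mode numbers $l,n$, so they can be summed if $n_0$ is large. With $Y=|x_\perp|$ and $p=|\xi_\perp|$, a pair of modes contributes at most $C\int|K|\,|g_n(Y',x_3')|\,Y'dY'dx_3'$, where
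\[
K=\iint J_{n+l}(pY)J_n(pY')\,e^{i((x_3-x_3')\xi_3-t\sigma)}a_l\;p\,dp\,d\xi_3 .
\]
For $p\ga1$, the Bessel function $J_n(pY)$ equals $\jb Y^{-1/2}\sum_\pm e^{\pm ipY}A_\pm(p)$, with amplitudes that are smooth uniformly in $Y$. Hence $\jb Y^{1/2}\jb{Y'}^{1/2}K$ is a sum of four planar integrals
\[
K_y=\iint e^{it(y\cdot(p,\xi_3)-\sigma)}A\,dp\,d\xi_3,\qquad ty=(\pm Y\pm Y',\,x_3-x_3'),
\]
with $A$ regular. If $|s|\ga1$, the planar Hessian is nondegenerate and $|K_y|\la t^{-1}$. This proves (i).

For (ii), we claim that an amplitude $s^jA$ gives
\begin{equation}\label{eq:airy}
|K_y|\la t^{-1}\big(d(y)+t^{-2/3}\big)^{(2j-1)/4}.
\end{equation}
Away from $s=0$ this follows as above, because there are no stationary points unless $d(y)\ga1$. Near a point of the fold, choose linear coordinates $(p_1,p_2)$ with $\p_1^2\sigma\neq0$. Stationary phase in $p_1$ gives $t^{-1/2}\int e^{it\psi}s^jA'\,dp_2$, with an error $\la t^{-3/2}$. The integral is over the curve $\p_1\sigma=y_1$, on which $\psi'=y_2-\p_2\sigma$ and $\psi''$ is a nonzero multiple of $s$. This curve crosses $s=0$ transversally, and $|\psi'|$ is comparable to $d(y)$ at the crossing.

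Use $s$ as the variable, and put $s_0=(d(y)+t^{-2/3})^{1/2}$. Van der Corput's second derivative test bounds the part $|s|\sim s_0$ by $s_0^j(ts_0)^{-1/2}$. On the dyadic parts $|s|\gg s_0$, the first derivative test gives $|s|^j/(ts^2)$. On $|s|\ll s_0$ it gives $s_0^j/(ts_0^2)$ if $d(y)\ge t^{-2/3}$; otherwise we use the trivial bound $s_0^{j+1}$. This proves \eqref{eq:airy}.

The mean square of \eqref{eq:airy} over $|(Y',x_3')|\le R$ is $\la t^{-2}(d(x/t)+\rho)^{j-1/2}$. The Cauchy--Schwarz inequality gives (ii).
\end{proof}

\begin{lemma}\label{lem:lin}
Let $g$ have frequencies $|\xi|\sim k\lesssim L$.
\begin{enumerate}
\item[(a)] If $\hat g$ is supported in a cube of side $\ell\lesssim k$, then $\|S(t)g\|_{L^2_IL^\infty}\la\ell^{1/2}\|g\|_{L^2}$.
\item[(b)] For $t\in I$, $\|\jb{x_\perp}^{-1/2}S(t)g\|_{L^2}\la T^{-1/2}\|\jb x^\beta g\|_{L^2}$.
\item[(c)] $\|\jb{x_\perp}^{-1/4}\theta(D)S(t)g\|_{L^2_IL^2}\la T^{1/2-1/40}\|g\|_{L^2}$.
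\end{enumerate}
The weights on the left may be translated arbitrarily.
\end{lemma}

\begin{proof}
Fix a branch. For (a) and (b), we rescale and localize to patches on which the Hessian is nondegenerate on a fixed plane.

(a) Restrict the remaining frequency variable to an interval of length $\ell$. Planar stationary phase bounds the kernel by $L^C\ell\jb t^{-1}$, and the $TT^*$ argument applies.

(b) Since the rank is at least two, we may assume $|\p_i\p_j\sigma|\ga1$ for some $i\in\{1,2\}$ and some $j$. Then
\[
\|S(t)g\|_{L^\infty_{x_i}L^2}\la t^{-1/2}\|g\|_{L^1_{x_j}L^2}\lesssim t^{-1/2}\|\jb x^\beta g\|_{L^2},
\]
and the first inequality is scale invariant. For $i=j$ it is the one-dimensional dispersive estimate. For $i\ne j$, apply it to each slice $x_j=\mathrm{const}$ of $g$. It is then H\"ormander's bound $t^{-1/2}$ for the operator $L^2_{\xi_i}\to L^2_{\xi_j}$ with kernel $e^{-it\sigma}a$ \cite[Ch.~IX]{St}. Integration in $x_i$ gives (b).

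(c) Let $\lambda=T^{-1/10}$. The part $|\theta|\le\lambda$ gains $\lambda$. The part $|\xi_\perp|\le\lambda$ gains $\lambda^{1/4}$ by Hardy's inequality in the plane. The rest splits into two parts, on each of which $|v_i|\ga\lambda^2$ for one $i\in\{1,2\}$. There we use \eqref{eq:kato} for $|x_i|\le T^{1/2}$, and the decay of the weight elsewhere.
\end{proof}

\subsection{Admissible majorants}
The energy estimate requires more than a bound in $L^1L^\infty$.

\begin{definition}
A function $M\ge0$ on $I\times\R^3$ is \emph{admissible} if $\|M\|_{L^2L^\infty}\le T^{-1/2}$ and there is $w(t,x_3)$ with
\[
0\le w\le1,\qquad TM^2\le\p_3w,\qquad|\p_tw|\le C_0L^2\p_3w .
\]
Here $C_0$ is a large absolute constant. We denote by $\|F\|_{\cD_T}$ the infimum of all $\lambda$ such that, for every $k$ and every $j\le6$, there is an admissible $M$ with
\[
|P_k\Omega^jF|\le\lambda\min(k^{\gamma/100},k^{-20})\big(T^{-1}\jb{x_\perp}^{-1/4}+T^{-\gamma/4}(T^{-1}+M)\big).
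\]
\end{definition}

Translates and averages of admissible functions are admissible. From now on, $M$ denotes an admissible function that may change from line to line.

\begin{lemma}\label{lem:adm}
Let $u_\nu$ be free waves as in Lemma \ref{lem:lin}(a), with cubes of side $\ell_\nu$. Then
\[
\sum_\nu|u_\nu|^2\la TM^2\sum_\nu\ell_\nu\|u_\nu(0)\|_{L^2}^2 .
\]
In particular, $|F|\la T^{1/2}\|F\|_\cA M$ if $F$ has frequencies $\lesssim L$. For any $F$, we have $|F|\lesssim T\|(F,\p_tF)\|_{L^\infty H^3}M$.
\end{lemma}

\begin{proof}
The $L^2L^\infty$ bound is Lemma \ref{lem:lin}(a). Let $e_\nu=\int|u_\nu|^2dx_\perp$ and $\phi=L\jb{Lx_3}^{-2}$. Bernstein's inequality gives $|u_\nu|^2\lesssim\ell_\nu^2\,\phi*e_\nu$. The operator $\sC\p_3$ is a skew-adjoint differential operator of order two. Hence $\p_te_\nu$ is the $x_3$-derivative of a flux bounded by
\[
C\int(|u_\nu|^2+|\nabla u_\nu|^2)dx_\perp\lesssim L^2\phi*e_\nu .
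\]
Since $\phi*\phi\lesssim\phi$, we can take for $w$ a multiple of $\sum\ell_\nu\int_{-\infty}^{x_3}\phi*e_\nu$. The second claim follows by summing over frequencies and averaging. For the last one, take $\p_3w$ proportional to $\sup_{t,x_\perp}|F|^2$ and use Sobolev's inequality.
\end{proof}

\begin{prop}\label{prop:free}
\textup{(a)} If $\|g\|_{N_1,\beta}+T^{-10}\|g\|_{N/2}\le1$, then for $j\le6$
\[
|P_k\Omega^jS(t)(1-Z_\delta)g|\la\delta^{-1}T^{-\gamma/2}(T^{-1}+M),\qquad\|S(t)(1-Z_\delta)g\|_{\cD_T}\lesssim\delta^{-1}.
\]
\textup{(b)} Suppose that, for every $k$, $P_kZ_\delta g=\int S(-t')P_kZ_\delta G_k(t')\,dm(t')$, where $m$ is a measure on $[0,T/2]$ and
\begin{equation}\label{eq:G}
\int\sum_{|a|\le N_1}\|\jb{x_\perp}^{-1/2}\Gamma^aG_k\|_{L^1}\,dm\le\lambda .
\end{equation}
Then $\|S(t)Z_\delta g\|_{\cD_T}\lesssim\lambda$.
\end{prop}

\begin{proof}
(a) Frequencies $k\notin[T^{-10},L]$ are negligible by Bernstein's inequality. For the others, the second bound follows from the first. Rescale with $\varrho=\min(1,k)$ and normalize the data. By \eqref{eq:scale} and Lemma \ref{lem:adm}, it suffices to split the rescaled wave into terms of two kinds:
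\[
|u|\la\delta^{-1}\tau^{-1-\gamma/2},\qquad\text{or}\qquad
|u|^2\la\sum|u_\nu|^2\ \text{ with }\ \sum\ell_\nu\|u_\nu(0)\|^2_{L^2}\la\delta^{-2}\tau^{-1-\gamma}.
\]
Atoms with $R\ga\tau$ are of the second kind, with a single cube. We distinguish three zones for the others.

\emph{Near the poles} the Hessian is invertible. If $R\le\tau^{1/2}$, then $|u|\la\tau^{-3/2}R^{3/2-\beta}\le\tau^{-1-\gamma/2}$. If $R>\tau^{1/2}$, we cut the frequencies into cubes of side $\ell=R/\tau$. By \eqref{eq:loc} the resulting waves have overlap $\la1$, and $\ell R^{-2\beta}\le\tau^{-1-\gamma}$.

\emph{Away from the poles and the equator} we have $|x_\perp|\ga\tau$ by \eqref{eq:loc}. Theorem \ref{thm:disp}(ii) gives
\begin{equation}\label{eq:off}
|u|\la\tau^{-3/2}R^{1-\beta}(R/\tau)^{-1/4}\le\tau^{-1-\gamma}.
\end{equation}

\emph{Near the equator} we localize dyadically to $|\xi_3|\sim\delta'\gtrsim\delta$. This is a convolution in $x_3$, so Theorem \ref{thm:disp}(i) still applies. If $\delta'\le\tau^{-2/5}$, the $L^2$ norm is $\la\delta'^{1/2}\le\delta'^{-1}\tau^{-3/5}$. Otherwise, the atoms with $R\ga\delta'\tau$ have norm $\la(\delta'\tau)^{-\beta}$. The remaining ones live in $|x_\perp|\ga\delta'\tau$ by \eqref{eq:loc}, and there
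\[
|u|\la(\delta'\tau)^{-1/2}\tau^{-1}R^{1-\beta}\le\tau^{-1}(\delta'\tau)^{-\gamma}.
\]

(b) The cutoffs $\chi(D_3/\delta k)$ are again convolutions in $x_3$. Apply Theorem \ref{thm:disp}(i) with $L=C\jb k$, which does not depend on $T$. For $k\le1$, rescaling replaces both weights $\jb{x_\perp}$ by $|x_\perp|+k^{-1}$. This gives the bound $\lambda T^{-1}k^{1/4}\jb{x_\perp}^{-1/4}$. For $k\ge1$, the derivatives in \eqref{eq:G} compensate the powers of $k$. This fixes $N_1$.
\end{proof}

\section{Whistler and ion cyclotron waves}\label{sec:nl}

For $U=(u,b)$, let $U^i=u$ and $U^e=u-\curl b$ be the ion and electron velocities. With the Leray projection $\mathbb P$, define
\begin{align*}
\cB(U,V)&=\big(\mathbb P(U^e\times V^e-U^i\times V^i),\ -\curl(U^e\times V^e)\big),\\
\cT(U,V,W)&=\int\det(U^e,V^e,W^e)-\det(U^i,V^i,W^i)\,dx .
\end{align*}
The form $\cT$ is alternating, and it equals $\langle\cB(U,V),W\rangle$ if $W$ is divergence free. After cancellation, every term of $\cB$ contains a derivative. The inverse of $\sC$ is $\sK(u,b)=(-\curl u-b,-u)$, and $(\sK U)^e=-b$. Thus \eqref{eq:nl} becomes
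\[
\p_tU+\sC\p_3U=\cN:=\cB(U,V),\qquad V=\sK U .
\]
If $W=(u,b)$ is divergence free and $W'=(u',b')$ is arbitrary, then
\[
\cT(W,\sK W,W')=\int(u\times\curl u+\curl b\times b)\cdot u'+\big((u-\curl b)\times b\big)\cdot\curl b' .
\]
Since $\curl b\times b=\dive(b\otimes b)-\frac12\nabla|b|^2$, and likewise for $u$, we obtain
\begin{equation}\label{eq:noloss}
|\cT(W,\sK W,W')|\lesssim\|W\|_{L^2}^2\|W'\|_{W^{2,\infty}}.
\end{equation}

We use the weights
\[
X=\sum_h\Pi_hx\Pi_h,\qquad\cJ=S(t)XS(-t)=X-tv(D).
\]
On divergence-free fields $x=X+\cR$, where $\cR$ is a multiplier with $|\p^\alpha\cR|\lesssim r^{-1-|\alpha|}$. Since $|\nabla|\Pi_h\hat g||\le|\Pi_h\nabla\Pi_h\hat g|$, Hardy's inequality gives $\||D|^{-1}g\|_{L^2}+\|xg\|_{L^2}\lesssim\|Xg\|_{L^2}$.

Put $q=h-v_3=-\theta^2rh'$ and $E=\cJ_3V$. Then $tU=tq(D)V-E+X_3V$, so
\begin{equation}\label{eq:split}
\cN=Q(U,U)-t^{-1}\cB(E,V)+t^{-1}\cN',
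\end{equation}
where $\cN'=\cB(X_3V,V)$ and
\[
Q(U,U')=\tfrac12\cB(q\sK U,\sK U')-\tfrac12\cB(\sK U,q\sK U').
\]
The factor $x_3$ cancels in $\cB(x_3V,V)$. Hence $\cN'$ consists of products of derivatives of $V$ with derivatives of $V$ or $\cR V$.

\subsection{The bootstrap}
We start at time $t=1$. To construct the solution, we replace $\cB$ by $\Theta\cB(\Theta\,\cdot,\Theta\,\cdot)$ with $\Theta=\chi(|D|/n)$. The truncated nonlinearity is bounded and tame in the norms below, and the $L^2$ norm is conserved. Thus the truncated problem has a global solution. The operator $\Theta$ commutes with $\Gamma$ and with all multipliers, its commutator with $x$ is bounded, and it preserves the antisymmetry of $\cT$. All estimates are uniform in $n$, and we omit $\Theta$ from the notation.

Let $f(t)=S(-t)U(t)$ and $\eps_1=C_1\eps$, with $C_1$ large. We assume the following up to a time $t^*$, for all dyadic $T<t^*$:
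\begin{align}
\|U(t)\|_N&\le\eps_1t^\epsilon,\tag{B1}\\
\|\cI\cN\|_\cA+T^{-1}\|\cI\cJ\cN\|_\cA&\le\eps_1T^{-\beta},\tag{B2}\\
\|S(t)(f(2T)-f(T))\|_{\cD_{T'}}&\le\eps_1T^{-\gamma/8}\qquad\text{if }4T\le t^*\text{ and }T'\ge4T.\tag{B3}
\end{align}

By (B2), $\|\cJ U\|_\cA\lesssim\eps_1T^{1-\beta}$. We also need a crude bound with many derivatives. Let $y=\|\cJ U\|_{N-3}$. In $x\cN$, place the weight on the factor with fewer derivatives and interpolate with the $L^2$ bound. This gives $y'\lesssim\eps_1^2t^2+\eps_1^{4/3}t^{1/3}y^{2/3}$, hence $y\lesssim\eps_1t^4$.

Consequently $U$, $\cJ U$ and the nonlinear terms below grow at most like $T^{10}$ in $\|\cdot\|_{N/2}$. For large $N$, their parts with $|D|+|\Omega|\ge L$ are $O(T^{-100})$, even after $2N_1$ derivatives. So \emph{bounds in $L^2$ or $\cA$ extend to $2N_1$ derivatives $\Gamma$ at the cost of replacing $\lesssim$ by $\la$}. We use this freely. Applying $\|\jb x^\beta g\|_{L^2}\le\|g\|_{L^2}^{1-\beta}\|\jb xg\|_{L^2}^\beta$ to the dyadic pieces in $|D|$ and $|\Omega|$ of each increment of $f$, we get
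\begin{equation}\label{eq:fbeta}
\|f(t)\|_{2N_1,\beta}\la\eps_1 .
\end{equation}

\begin{lemma}\label{lem:decay}
On $I$ we have $\||D|^{-1}U\|_\cA\la\eps_1$ and, with $z=x/T$,
\begin{equation}\label{eq:decay}
\sum_{|a|\le6}|\Gamma^aU|\lesssim\eps_1\big(T^{-1}\jb z^{-2}+T^{-\gamma/4}\jb z^{-1}M\big).
\end{equation}
Let $U'$ be $U$ or $S(t)f(T)$, and let $F$ have frequencies $\sim k'$, where $k,k'\lesssim L$. Then
\begin{equation}\label{eq:gain}
\big\||\theta(D)P_kU'|\,|F|\big\|_{L^1L^2}+\big\||P_kU'|\,|\theta(D)F|\big\|_{L^1L^2}\la\eps_1T^{-\gamma/4}\|F\|_\cA .
\end{equation}
\end{lemma}

\begin{proof}
We first show that $\|U'\|_{\cD_T}\lesssim\eps_1$. The contribution of $f(1)$ is covered by Proposition \ref{prop:free}, with $G_k=U_0$, or by Lemma \ref{lem:adm} if $T=1$. The increments up to time $T/2$ are covered by (B3). The rest has $\cA$ norm $\lesssim\eps_1T^{-\beta}$, and Lemma \ref{lem:adm} applies.

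Since $\cN$ is in divergence form, it follows that $\||D|^{-1}\cN\|_{L^1L^2}\lesssim\eps_1^2$ on each dyadic interval. This gives the first claim.

For $W=v(D)^j\Gamma^aU$ with $j\le2$, we now know that $|W|\lesssim\eps_1(T^{-1}+T^{-\gamma/4}M)$. Moreover $xW=tv(D)W+\cJ W+\cR W$. Lemma \ref{lem:adm} therefore gives
\[
\jb z|W|\lesssim|W|+|v(D)W|+\eps_1T^{-\gamma/4}M .
\]
Using this twice proves \eqref{eq:decay}.

The second term of \eqref{eq:gain} is bounded by the $\cD_T$ estimate and Lemma \ref{lem:lin}(c). For the first, take $\delta\sim T^{-\gamma/4}$. The kernel of $\theta(D)Z_\delta$ at frequency $k$ has $L^1$ norm $\lesssim\delta$. By \eqref{eq:fbeta}, Proposition \ref{prop:free}(a) and (B2), $\|(1-Z_\delta)P_kU'\|_{L^1L^\infty}\la\eps_1\delta^{-1}T^{-\gamma/2}$.
\end{proof}

In particular, by interpolation,
\begin{equation}\label{eq:L1}
\|\jb zU\|_{L^1_IW^{6,\infty}}\lesssim\eps_1,\qquad\|U\|_{L^1_IW^{6,3}}\la\eps_1T^{2/3}.
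\end{equation}

\subsection{Bilinear estimates}
Let $\eta,\zeta$ be the input frequencies of $Q$ and $\xi=\eta+\zeta$ the output frequency, with branch $h_*$ and phase $\sigma_*$. Set
\[
\Delta v=v(\eta)-v(\zeta),\qquad\Phi=\sigma(\eta)+\sigma(\zeta)-\sigma_*(\xi).
\]
Localize the inputs to fixed branches and to dyadic frequencies $k_1,k_2\in[T^{-10},L]$; the rest is negligible. Put $\varrho=\min(1,\max(k_1,k_2))$. Apart from bounded multipliers acting on the output, the symbol is
\[
\varrho\,\mathfrak b(\eta,\zeta)\,\big(q(\eta)-q(\zeta)\big),
\]
with $\mathfrak b$ regular in $(\eta/k_1,\zeta/k_2)$. Using rotation invariant regular cutoffs, we split $Q$ into $\la1$ operators $B$ of three types.
\begin{enumerate}
\item[(I)] $q(\eta)-q(\zeta)=(\theta(\eta)a_1+\theta(\zeta)a_2)\cdot\Delta v$ on the support, with $a_1,a_2$ regular.
\item[(II)] One input is near the equator and the other is near a pole. Moreover $|\Phi|\ga\varrho^2$ and $|\theta(\xi)|\ga1$.
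\item[(III)] Both inputs satisfy $|v_\perp|\ga\varrho$.
\end{enumerate}
In types II and III the inputs are on the same branch and $k_1,k_2\gtrsim\varrho$.

To see this, note that the region $|\Delta v|\ga\varrho$ is of type I. By Lemma \ref{lem:geo}(c), it includes all pairs on different branches and all pairs with $\min(k_1,k_2)\ll\varrho$. Outside this region and type III, each input is within an angle $L^{-C}$ of the equator or of a pole. Near the poles, $q$ is a smooth function of $(v_3,|v_\perp|^2)$ by Lemma \ref{lem:geo}(b). The same is true near the equator, where $q$ is also divisible by $|v_\perp|^2$ and $v_\perp=\theta h'\xi_\perp$. So two inputs of the same kind give type I. Finally, let $\eta$ be equatorial and $\zeta$ polar. Then $|\theta(\xi)|\ga1$ and $|\xi|-|\zeta|\ga\varrho$. As $r=|h-1/h|$, we get $|h(|\zeta|)-h_*(|\xi|)|\ga\varrho$. Thus the second term dominates in the identity
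\begin{equation}\label{eq:Phi}
\Phi=\eta_3\big(h(|\eta|)-h(|\zeta|)\big)+\xi_3\big(h(|\zeta|)-h_*(|\xi|)\big),
\end{equation}
and we are in type II.

The main estimate concerns type III. We state it in rescaled variables, for the symbol $\mathfrak b\,(q(\eta)-q(\zeta))$ and on the interval $[\tau,2\tau]$.

\begin{lemma}\label{lem:res}
Let $\tau\ge T^{1/100}$, and let $u_1,u_2$ be free waves whose data satisfy $[\jb x^\beta g_i]\le1$. There are $c,C>0$, independent of $\gamma$, such that for $B$ of type III
\[
\|\cI B(u_1,u_2)\|_\cA\la\tau^{-\beta-\gamma/2}+\tau^{-1/2}\min(1,\varrho^{-C}\tau^{-c}).
\]
\end{lemma}

\begin{proof}
We include the frequency cutoffs of $B$ in $u_1,u_2$. By \eqref{eq:off} and Lemma \ref{lem:lin}(a), $\|u_i\|_{L^1L^\infty}\la\tau^{-\gamma}$. Hence atoms of radius $\ga\tau$ contribute $\la\tau^{-\beta-\gamma}$. So let $g_i$ be atoms of radii $R_i\le L^{-C}\tau$, and put $R=\max(R_1,R_2)$. The waves then live in $|x_\perp|\ga\tau$.

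\emph{Step 1: a bound without oscillation in time.} Since $q$ is a smooth function of $(v_3,s)$,
\[
q(\eta)-q(\zeta)=a_0\,\Delta v_3+a_1s(\eta)+a_2s(\zeta)
\]
with regular coefficients. For any regular multiple of $\Delta v$, one integration by parts in $\eta$ gives the $L^1L^2$ bound
\begin{equation}\label{eq:dv}
\la\tau^{-1-\gamma}R^{1-\beta}.
\end{equation}
By symmetry, it remains to consider $(s(D)u_1)u_2$. Let $\rho_i=R_i/\tau+\tau^{-2/3}$. By \eqref{eq:loc}, only frequencies with $s^2\la d_0+\rho_1+\tau^{-1/2}$ reach the region $d(x/t)\le d_0$. Hence
\[
\|s(D)u_1\|_{L^2(d\le d_0)}\la(d_0+\rho_1)^{3/8}[g_1].
\]
Decompose dyadically in $d\ge\tau^{-2/3}$. Put the factor with the smaller radius in $L^\infty$, using Theorem \ref{thm:disp}(ii), and the other one in $L^2$. If $R_2\le R_1$, we also use $(d+\rho_1)/(d+\rho_2)\le R_1/R_2$. In both cases,
\begin{equation}\label{eq:crude}
\|(s(D)u_1)u_2\|_{L^2(d\le d_0)}\la\tau^{-3/2}\min(R_1,R_2)^{3/4}R^{1/4}(d_0+\rho_1)^{1/8}[g_1][g_2].
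\end{equation}
The $L^1L^2$ norm is therefore $\la\tau^{-1/2}R^{-2\gamma}$. This proves the lemma with the minimum replaced by $1$, and it settles the case $R\ge\tau^{3/4}$. From now on $R\le\tau^{3/4}$, so that \eqref{eq:dv} is at most $\tau^{-5/8}$.

\emph{Step 2: the caustic.} Let $\tau^{-1/8}\le\kappa\le1$, and insert the cutoff $\chi(s(\eta)/\kappa)$. Up to a negligible error, this turns $g_1$ into a function $g_1'$ supported in a ball of radius $R_1'=L^C\max(R_1,\kappa^{-1})$. The trace inequality $\|\hat g_1\|^2_{L^2(|s|\le2\kappa)}\la\kappa R_1\|g_1\|_{L^2}^2$, valid on the frequency support of $B$, shows that $[g_1']\la(R_1')^{-1/2}$. The corresponding wave lives in $d\la\kappa^2$. By \eqref{eq:crude}, this part contributes $\la\tau^{-1/2}\kappa^{1/4}$.

\emph{Step 3: reduction to opposite signs of $s$.} It remains to treat $|s(\eta)|\ge\kappa$. From here on, $\la$ allows powers of $\Lambda=L/(\kappa\varrho)$. We shall prove the bound $\la\tau^{-1/2-c}$. Taking for $\kappa$ a small negative power of $\tau$ then proves the lemma. We may assume that $\Lambda$ is smaller than any fixed power of $\tau$.

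Cut the symbol into cubes of side $\Lambda^{-C}$. For a fixed sign of $s$, $q$ is a smooth function of $v$. So \eqref{eq:dv} applies unless the cube is within $\Lambda^{-C}$ of
\[
\mathcal S=\{(\eta,\zeta):\ \Delta v=0,\ v_\perp\ne0,\ s(\eta)s(\zeta)<0\}.
\]
We need two facts about $\mathcal S$, which we state in the original variables.

First, each component of $\mathcal S$ is parametrized analytically by the common velocity, which ranges over the connected region between the axis and the caustic. As $v_\perp\to0$, one input tends to the equator and the other to a pole. By \eqref{eq:Phi}, $\Phi$ then has a nonzero limit. Hence $\mathcal S\cap\{\Phi=0\}$ is semialgebraic of dimension at most two. So is the closure $\Sigma$ of its projection to the variable $\zeta$.

Second, $\nabla\sigma_*(\xi)\ne v(\eta)$ on $\mathcal S$. Indeed, equality would force the same branch and $\xi\in\{\pm\eta,\pm\zeta\}$. Then $\eta$ and $\zeta$ would be parallel. They would have the same $\theta^2$ and the same $v_3$, hence the same $s$, a contradiction. Note also that both velocities lie in one meridian plane.

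On the remaining cubes, we separate variables and consider $F=\phi(t/\tau)u_1u_2$, where $\phi$ is a bump function equal to $1$ on $[1,2]$. By symmetry, assume $R_1\le R_2$. Theorem \ref{thm:disp}(i) gives
\begin{equation}\label{eq:u1}
\|u_1\|_{L^\infty}\la\tau^{-3/2}R_1[g_1]\lesssim\tau^{-3/2}R_1^{1/2},
\end{equation}
so $\|F\|_{L^2L^2}\la\tau^{-1}$. By \eqref{eq:duh}, it suffices to show $\|\tilde F(\mu)\|_{L^2}\la\tau^{-1/2-c}$ for $|\mu|\le\tau^{-1/2}$.

\emph{Step 4: small $R_1$.} Consider the compact set on which
\[
\lambda^{-1}\le|\eta|,|\zeta|\le\lambda,\quad|v_\perp|\ge\lambda^{-1},\quad s(\eta)s(\zeta)\le-\lambda^{-1},\quad\dist(\zeta,\Sigma)\ge\lambda^{-1}.
\]
There $|\Phi|+|\Delta v|$ is positive, hence $\gtrsim\lambda^{-C}$. Take $\lambda=\tau^{c_1}$ with $c_1$ small. Then $|\Phi|+|\Delta v|\ge\tau^{-1/5}$ on our cubes, unless $\zeta$ lies in a neighborhood of $\Sigma$ of width $\la\lambda^{-1}$. Split $\hat g_2$ with a smooth cutoff to this neighborhood. The outer part is negligible, by integration by parts in $t$ or in $\eta$, since $R\le\tau^{3/4}$. The neighborhood has measure $\la\lambda^{-1}$, and $H^{1/2}\subset L^3$. So the inner part has $L^2$ norm $\la\ell:=\lambda^{-1/6}$. If $R_1\le\ell^{-1}$, then \eqref{eq:u1} gives $\|\tilde F(\mu)\|_{L^2}\la\tau^{-1/2}\ell^{1/2}$.

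\emph{Step 5: large $R_1$.} Let $R_1>\ell^{-1}$. By duality, it suffices to bound $\iint_{t\sim\tau}|u_1u_2\psi|$, where $\psi$ is a free wave of norm one with the output frequencies of the cube. Partition $g_1=\sum g_\nu$ smoothly, according to squares of side $\ell$ in the variables $(|v_\perp|,v_3)$. These cutoffs commute with $\Omega$, and they enlarge the radius only by a factor $\la1$. Also $\sum[g_\nu]^2\lesssim[g_1]^2$. By \eqref{eq:loc}, the wave of $g_\nu$ lives where $x/t$ is in the ring generated by the tripled square. These rings have bounded overlap.

The squares with $[g_\nu]\le\ell^{1/8}[g_1]$ improve \eqref{eq:u1} by a factor $\ell^{1/8}$. They contribute $\la\tau^{-1/2}\ell^{1/8}$.

There are $O(\ell^{-1/4})$ other squares. Cut the relevant part of each ring into $\la\ell^{-1/2}$ arcs of length $\ell^{1/2}$. Each arc lies within distance $\la\ell$ of its tangent line. By the second fact above, it lies in a slab $|e\cdot x/t-c|\la\ell$ such that $|e\cdot\nabla\sigma_*-c|\ga1$ on the frequencies of $\psi$. By \eqref{eq:kato}, the integral of $|\psi|^2$ over all these slabs is $\la\ell^{-3/4}\cdot\ell\tau$. These squares therefore contribute
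\[
\la\tau^{-3/2}R_1^{1/2}\cdot\tau^{1/2}R_2^{-1/2}\cdot(\ell^{1/4}\tau)^{1/2}\le\tau^{-1/2}\ell^{1/8}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:Q}
We have
\[
\|\cI Q(U,U)\|_\cA+T^{-1}\|\cI\cJ Q(U,U)\|_\cA\la\eps_1^2T^{-\beta-\gamma/4}.
\]
Each $B$ of type III satisfies the same bound with an additional factor $\varrho$.
\end{prop}

\begin{proof}
We first show that, for all three types and any regular $\mathfrak b$,
\begin{equation}\label{eq:B}
\|\cI B(U,U)\|_\cA\la\varrho\,\eps_1^2T^{-\beta-\gamma/4}.
\end{equation}

For type I, substitute $tv(D)=x-\cJ-\cR$ in both inputs. The factors $x$ cancel up to derivatives of the symbol. What remains is $\varrho t^{-1}$ times products of $U$ with $\cJ U$ or with $|D|^{-1}U$. The former carry a factor $\theta$, so \eqref{eq:gain} applies. The latter are $\la\eps_1^2$ in $L^1L^2$.

For types II and III, we may replace $U$ by $S(t)f(T)$, by (B2) and \eqref{eq:gain}. After rescaling, \eqref{eq:scale} leaves the prefactor
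\[
\eps_1^2\varrho^{3/2+2\beta}=\varrho\,\eps_1^2T^{-\beta}\cdot\varrho^{1/2}\tau^\beta .
\]
If $\tau\le T^{1/100}$, the trivial bound $\tau$ for the rescaled integral suffices. Otherwise, type III follows from Lemma \ref{lem:res}. Indeed, $\varrho^{1/2}\tau^{-\gamma/2}\le T^{-\gamma/2}$ and $\varrho^{1/2}\min(1,\varrho^{-C}\tau^{-c})\le T^{-c'}$ with $c'$ absolute. We choose $\gamma\le\min(c'/2,\frac1{100})$.

For type II, use \eqref{eq:duh} with a smooth time cutoff and $\mu_0=L^{-C}$. The first term is negligible since $|\Phi|\ga1$. The second is bounded by the product of two $L^4_{t,x}$ norms. The equatorial wave has norm $\la\tau^{-1/4}$, by Theorem \ref{thm:disp}(i) and interpolation with $L^2$. A polar atom has norm $\la\min(\tau^{-1/2}R^{1/4},R^{-1/2})$, by stationary phase and Lemma \ref{lem:lin}(a). These bounds sum to $\tau^{-1/3}$. The product is $\tau^{-7/12}$, which proves \eqref{eq:B}.

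Moving $x$ onto the first input, we find
\[
\cJ Q(U,U)=Q(\cJ U,U)+tQ(v(D)U,U)-tv(D)Q(U,U)+\text{commutators}.
\]
The first term is bounded by \eqref{eq:gain}, and the next two by \eqref{eq:B}. Commutators with the input multipliers cost at most $|D|^{-1}$, so they are $\la\eps_1^2$ in $L^1L^2$. Commutators with the output projections cost $|D|^{-1}$ on the output. To bound them, apply \eqref{eq:split} before the Leray projection. The term $\cN$ is in divergence form. For the other two terms, use $L^{6/5}\subset\dot H^{-1}$ and \eqref{eq:L1}. The total is $\la\eps_1^2T^{1-\beta-1/3}$.

The argument for a single $B$ of type III is the same. In this case $q(\eta)-q(\zeta)$ is a regular multiple of $\xi$, since $q$ is even, and this absorbs $|D|^{-1}$ on the output.
\end{proof}

\subsection{The critical interaction}
The bound on $E$ given by (B2) has no room to spare. We improve it by an energy estimate.

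\begin{lemma}\label{lem:E}
On $I$ we have $\|E\|_{L^2}\la\eps_1T^{1-\beta-\gamma/4}$.
\end{lemma}

\begin{proof}
We have $(\p_t+\sC\p_3)E=\cJ_3\sK\cN$ and $\cJ_3\sK=X_3\sK-t+tq\sK$. By \eqref{eq:split},
\begin{gather*}
(\p_t+\sC\p_3)E=(1-t^{-1}X_3\sK)\cB(E,V)+F,\\
F=\cJ_3\sK\big(Q(U,U)+t^{-1}\cN'\big)-q\sK\cB(E,V).
\end{gather*}
We claim that $\|\cI F\|_{L^\infty H^3}\la\eps_1^2T^{1-\beta-\gamma/4}$. For $Q$ this is Proposition \ref{prop:Q}. By \eqref{eq:L1}, $\|t^{-1}\cJ\cN'\|_{L^1L^2}\la\eps_1^2$. For the last term, pair it with a free wave, move $q$ onto that wave, and apply \eqref{eq:gain}.

Let $E'=E-\cI F$. Since $\cT$ is alternating, $\langle\cB(E',V),E'\rangle=0$. Moreover,
\[
t^{-1}\langle X_3\sK\cB(E',V),E'\rangle=-\cT\big(E',\sK E',t^{-1}x_3V\big)+\text{commutators}.
\]
By \eqref{eq:noloss}, the main term is $\lesssim\|\jb zU\|_{W^{3,\infty}}\|E'\|_{L^2}^2$. The commutators keep the factor $t^{-1}$, contain no $x_3$, and contain at most one $\cR$, which maps $L^2$ to $L^6$. By \eqref{eq:L1}, their time integral is $\la\eps_1^3T^{2-2\beta-1/3}$. In the terms containing $\cI F$, no derivative needs to fall on $E'$. Gronwall's inequality and \eqref{eq:L1} give
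\[
\sup_I\|E\|_{L^2}\le(1+C\eps_1)\|E(T)\|_{L^2}+CL^C\eps_1^{3/2}T^{1-\beta-\gamma/4}.
\]
We conclude by iterating over dyadic times.
\end{proof}

Combining \eqref{eq:split}, Proposition \ref{prop:Q}, Lemma \ref{lem:E} and \eqref{eq:L1}, we obtain
\begin{equation}\label{eq:B2}
\|\cI\cN\|_\cA+T^{-1}\|\cI\cJ\cN\|_\cA\la\eps_1^2T^{-\beta-\gamma/4}.
\end{equation}

\begin{lemma}\label{lem:inc}
If $2T\le t^*$ and $T'\ge4T$, then $\|S(t)(f(2T)-f(T))\|_{\cD_{T'}}\lesssim\eps_1^2T^{-\gamma/8}$.
\end{lemma}

\begin{proof}
In this proof $\la$ refers to $L=2T^\epsilon$, not to $T'$. Write $f(2T)-f(T)=g_0+\sum g_B$, where $g_B=\int_IS(-t)B(U,U)dt$ and $B$ runs over type III. Assign $\varrho=1$ to $g_0$. By Proposition \ref{prop:Q}, \eqref{eq:B2} and interpolation, each piece $g$ satisfies
\[
\|g\|_{N_1,\beta}+T^{-10}\|g\|_{N/2}\la\varrho\,\eps_1^2T^{-\gamma/4}.
\]
Take $\delta=\varrho L^{-C_2}$ with $C_2$ large. Proposition \ref{prop:free}(a), at time $T'$, bounds the contribution of $(1-Z_\delta)g$. For $Z_\delta g$, we verify \eqref{eq:G} with $\lambda\la\eps_1^2T^{-\gamma}$. By Lemma \ref{lem:lin}(b) and \eqref{eq:fbeta},
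\begin{equation}\label{eq:wL1}
\|\jb{x_\perp}^{-1/2}UF\|_{L^1}\la\eps_1T^{-1/2}\|F\|_{L^2}.
\end{equation}
This is uniform under translation of either factor, and it extends to $N_1$ derivatives.

The operator $Z_\delta$ annihilates the terms of type II. Up to negligible products and multipliers on the output, the remaining forcing in $g_0$ is $t^{-1}$ times a product of $U$ with $\cJ U$, $|D|^{-1}U$ or $U$. By \eqref{eq:wL1}, it contributes $\la\eps_1^2T^{-1/2}T^{1-\beta}=\eps_1^2T^{-\gamma}$.

For $g_B$, fix an output branch and work in rescaled variables. For each input, the horizontal frequency equals $v_\perp/(\theta h')$. It is thus a smooth function of $v_\perp$, $h$ and the vertical frequency, and it is odd in the latter. Therefore
\[
|\xi|\la|\Delta v|+|h(|\eta|)-h(|\zeta|)|+|\xi_3|\la|\Delta v|+|\Phi|+\varrho^{-1}|\xi_3|,
\]
where we used \eqref{eq:Phi} and $|\eta_3|\ga1$. For $|\xi_3|\lesssim\delta|\xi|$, the last term can be absorbed if $C_2$ is large. Conversely, $\Phi$, $\Delta v$ and $q(\eta)-q(\zeta)$ are $\la|\xi|$ there. These bounds are stable under $\p_\eta$, $|\xi|\p_{\xi_\perp}$ and $\delta|\xi|\p_{\xi_3}$. Multiplying and dividing by $\Phi^2+|\Delta v|^2$, we obtain
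\[
q(\eta)-q(\zeta)=a\cdot\Delta v+a'\Phi .
\]
On each dyadic output shell, $a$ and $a'$ have Fourier series in $(\xi,\eta)$ with absolute sum $\la1$.

Return to the original variables. The first term is treated like type I. In the second, we integrate by parts in time. This produces products $UU$ at the times $T$ and $2T$, and products $U\cN$ on $I$, all with coefficients $\la1$. Since $\|\cN\|_{L^1L^2}\la\eps_1^2$, \eqref{eq:wL1} bounds them by $L^C\eps_1^2T^{-1/2}$. Proposition \ref{prop:free}(b) completes the proof.
\end{proof}

\subsection{Global existence}
The last ingredient is proved in the appendix.

\begin{lemma}\label{lem:energy}
If \eqref{eq:decay} holds on $I$, then $\sup_I\|U\|_N\le(1+C\eps_1)\|U(T)\|_N$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:energy} gives $\|U(t)\|_N\lesssim\eps t^{C\eps_1}$, which improves (B1) if $C_1$ is large. For small $\eps_0$, \eqref{eq:B2} improves (B2). Lemma \ref{lem:inc} proves (B3) as soon as $2T\le t^*$, that is, before it is assumed. The quantities in (B1) and (B2) are continuous in $t^*$. Hence the bootstrap assumptions hold for all time, uniformly in the truncation.

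On bounded time intervals, the truncated solutions are bounded in $H^N\cap\jb x^{-1}L^2$ and are equicontinuous in $L^2$. A subsequence converges in $C_{\rm loc}H^{N-1}$ to a solution of \eqref{eq:nl}. It inherits the $H^N$ bound, the averaged decay given by \eqref{eq:decay}, and the bound $\|f(t)-f(T)\|_{L^2}\lesssim\eps T^{-\beta}$ on $I$. The last bound gives scattering.

If $U$ and $U+W$ are two solutions, antisymmetry gives $\frac12\frac d{dt}\|W\|_{L^2}^2=-\cT(W,\sK W,U)$. Uniqueness follows from \eqref{eq:noloss}.
\end{proof}

\appendix
\section{Technical Lemmas}

\begin{proof}[Proof of Lemma \ref{lem:geo}]
The eigenvalue and the determinant in (a) are computed in \cite[Section~3]{KY}. The Hessian equals $\theta h'\,\mathrm{Id}$ on the plane orthogonal to $\xi$, and $s=1$ where $\theta=0$. This gives the rank.

Write $h=\pm e^\lambda$, so that $r=2|\sinh\lambda|$, and put $m=\tanh\lambda$, $n=1+m-m^2$ and $y=\theta^2$. Then $-1<n\le\frac54$, $rh'=mh$ and $rh''/h'=m-m^2$. Hence
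\[
v_3=\pm e^\lambda(1+my),\qquad|v_\perp|^2=e^{2\lambda}m^2y(1-y),\qquad s=1-(2+n)y .
\]
For fixed $y$, $|v_3|$ has $\lambda$-derivative $e^\lambda(1+ny)>0$. It increases from $0$ to $\infty$ and equals $1$ at $\lambda=0$. This proves (c) and the first claim of (b). Along a level curve, $d\lambda/dy=-m/(1+ny)$. Therefore
\[
\frac{d|v_\perp|^2}{dy}=\frac{e^{2\lambda}m^2}{1+ny}\,s,\qquad
\frac{ds}{dy}=-(2+n)+\frac{ym(1-2m)(1-m^2)}{1+ny}.
\]
The last fraction is positive only for $0<m<\frac12$, where it is at most $\frac18$. Thus $ds/dy<0$. Also $s=1$ at $y=0$ and $s=-1-n<0$ at $y=1$.

These properties are invariant under rescaling. For $\varrho=0$ they follow from $v_3=\pm r(1+y)/2$, $s=1-3y$ and $|v_\perp|^2=v_3^2y(1-y)(1+y)^{-2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:energy}]
Let $w$ be the weight associated with $M$ in \eqref{eq:decay}. Convolve both $w$ and $\sup_{x_\perp}\sum_{|a|\le6}|\Gamma^aU|$ with $\jb{x_3}^{-2}$, and call the results $w$ and $m$. Then $m$ and $w'=\p_3w$ vary slowly:
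\[
m(x_3+y)\lesssim\jb y^2m(x_3),\qquad w'(x_3+y)\lesssim\jb y^2w'(x_3),\qquad|w''|\lesssim w'\lesssim1 .
\]
By the one-dimensional Sobolev inequality, $|\Gamma^aU|\lesssim m$ for $|a|\le5$. Put $w_k=\arctan(x_3/T)+w$ if $k\ge C_3L^2$, and $w_k=\arctan(x_3/T)$ otherwise. Here $C_3$ is a large constant. Since $\jb z^{-1}M\le T^{-1}\jb z^{-2}+TM^2$, \eqref{eq:decay} implies
\begin{equation}\label{eq:km}
km\lesssim\eps_1kw_k'+\mu(t),\qquad m\le\mu(t),\qquad\int_I\mu\,dt\lesssim\eps_1 ,
\end{equation}
for a suitable function $\mu$. For $k<C_3L^2$ we used $L^2T^{-\gamma/4}\|M\|_{L^1L^\infty}\lesssim1$.

Let $W=(W_u,W_b)=\Gamma^aU$ with $|a|\le N$. The Leibniz rule gives
\begin{equation}\label{eq:W}
(\p_t+\sC\p_3)W=\mathbb P\big[-(b\cdot\nabla)\sC W-(u\cdot\nabla)W+(0,F)+G\big].
\end{equation}
Here $F$ is a sum of terms $\Gamma b\,\nabla W_b'$, where $W'=\Gamma^{a'}U$ and $|a'|\le N$. The products in $G$ have at most $N+2$ derivatives in total and at most $N$ on each factor. The Gagliardo--Nirenberg inequality holds for the skew-adjoint operators $\Gamma$, by the usual integration by parts. Hence $\|G\|_{L^2}\lesssim\mu\|U\|_N$.

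For $k\ge k_0$, a large constant, let $Y_k^\pm=P_k\Pi_hW$ be the two whistler components, with $\pm h>1$. Set
\[
\mathcal M=\sum_{W,\pm}\sum_{k\ge k_0}k\int m|Y_k^\pm|^2dx+\mu\|U\|_N^2 .
\]
On the ion cyclotron branches, $h=O(k^{-1})$ and the magnetic component of a unit eigenvector is $O(k^{-1})$. Thus $P_k\nabla W_b$ and $P_k\sC W$ equal $k$ times an order zero multiplier applied to $Y_k^\pm$, plus a bounded multiplier applied to $P_kW$. Such multipliers are bounded on $L^2(m\,dx)$. If two factors $W$ have incomparable frequencies, then the coefficient carries the larger frequency, and its smoothness gives a summable bound $\mu\|U\|_N^2$.

Now $2\langle(b\cdot\nabla)\sC W,W\rangle=\langle[b\cdot\nabla,\sC]W,W\rangle$ has the same form as $\langle F,W_b\rangle$. The preceding remarks therefore give
\begin{equation}\label{eq:en1}
\frac d{dt}\|U\|_N^2\lesssim\mathcal M .
\end{equation}

Next apply $P_k\Pi_h$ to \eqref{eq:W}. At frequency $k$, its commutators with $b\cdot\nabla$ and $u\cdot\nabla$ have kernels bounded by $m(x_3)k^3\jb{k(x-y)}^{-10}$. Hence $Y=Y_k^\pm$ satisfies
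\[
(\p_t+i\sigma(D))Y=-(b\cdot\nabla)h(D)Y-(u\cdot\nabla)Y+G_k^\pm,\qquad\sum\int|G_k^\pm||Y_k^\pm|\lesssim\mathcal M .
\]
Pair this equation with $\pm w_kY$. The operator $\nabla h(D)$ is skew-adjoint and $|\nabla(w_kb)|\lesssim m$, so the first term on the right contributes $\lesssim k\int m|Y|^2$. The second contributes $\lesssim\mu\|Y\|_{L^2}^2$. In the truncated system these two terms acquire the real scalar multiplier $\Theta^2$, which changes nothing.

For the linear term, replace $\sigma$ by a smooth function supported in $|\xi|\sim k$. Taylor's formula gives $i[\sigma(D),w_k]=w_k'v_3(D)$, up to an operator whose quadratic form is $O(\int w_k'|Y|^2)$. On the frequencies of $Y$ we have $\pm v_3=a^2$, with a smooth symbol $a\sim k^{1/2}$. Commuting $a(D)$ with $w_k'$ produces an error of the same size. Also $\int w_k'|a(D)Y|^2\gtrsim k\int w_k'|Y|^2$, since $w_k'$ varies slowly. If $k_0$ and $C_3$ are large, this absorbs both the errors and the term $\p_tw_k$. Thus $\mathcal V=\sum\pm\int w_k|Y_k^\pm|^2$ satisfies $|\mathcal V|\lesssim\|U\|_N^2$ and
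\begin{equation}\label{eq:en2}
\frac{d\mathcal V}{dt}\ge c\,\mathcal G-C\mathcal M,\qquad\mathcal G=\sum k\int w_k'|Y_k^\pm|^2 .
\end{equation}

By \eqref{eq:km}, $\mathcal M\lesssim\eps_1\mathcal G+\mu\|U\|_N^2$. For a large constant $C_4$ and small $\eps_1$, \eqref{eq:en1} and \eqref{eq:en2} give
\[
\frac d{dt}\big(\|U\|_N^2-C_4\eps_1\mathcal V\big)\lesssim\mu\|U\|_N^2 .
\]
Gronwall's inequality proves the lemma.
\end{proof}

\end{document}
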